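\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eff}{_{\mathrm{eff}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\av}{\langle}{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Anomalous diffusion in oscillating cellular flows]
{Anomalous diffusion in oscillating cellular flows at intermediate and long time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

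\begin{abstract}
Tracer particles in a steady cellular flow need molecular diffusion to move between cells. If the cells oscillate, chaotic advection moves them instead. This paper studies the Solomon--Gollub model of oscillating convection rolls between rigid walls. We prove that, with no noise at all, a particle released on a cell boundary at a random phase of the oscillation converges on intermediate time scales to a fractional kinetic process of index $2/3$. We also prove that for an open and dense set of small amplitudes the effective diffusivity is of order $1/\kappa$ as the molecular diffusivity $\kappa$ vanishes. For these amplitudes there is therefore no finite ``residual diffusivity''. Versions of the second result hold for free walls.
\end{abstract}
\maketitle

\section{Introduction}

We study tracer particles carried by a row of convection rolls that oscillates sideways. When the rolls are steady, a particle can only change cells by molecular diffusion, and it is trapped for long periods in between. Iyer and Novikov~\cite{IN16} proved that this makes the variance grow sublinearly on intermediate time scales. Hairer, Iyer, Koralov, Novikov and Pajor-Gyulai~\cite{HIKNP18} then showed that the limit is a fractional kinetic process. When the rolls oscillate, the flow itself carries particles from cell to cell through a thin chaotic layer. This is the setting of the experiments of Solomon and Gollub~\cite{SG88}, and is a standard example of chaotic advection~\cite{CW91}.

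This paper addresses two questions about such flows. The first is how the effective diffusivity behaves when the molecular diffusivity vanishes. We show that it typically diverges, at the fastest possible rate (Theorem~\ref{thmLong}). The second is whether fractional kinetics can be produced by Hamiltonian chaos alone. We show that it can (Theorem~\ref{thmFK}).

\subsection{The long time behaviour.}

Let $X_t=(x_t,z_t)$ solve
\begin{equation}\label{eqnSDE}
  dX_t=v(X_t,t)\,dt+\sqrt{2\kappa}\,dW_t
\end{equation}
in the strip $\R\times[0,\pi]$, with normal reflection at the walls. The velocity is $v=(\del_z\psi,-\del_x\psi)$, where
\begin{equation}\label{eqnPsi}
  \psi=f(x,t)\sin^m z,\qquad f(x,t)=\sin(x+\eps\sin\omega t),\qquad m\in\{1,2\}.
\end{equation}
Here $\eps$ and $\omega$ are the amplitude and frequency of the oscillation. The choice $m=2$ gives rigid (no slip) walls. The choice $m=1$ gives free walls, and reduces at $\eps=0$ to the flow studied in~\cite{IN16}. All our results and proofs also apply to $f=\sin x+\eps\sin\omega t\cos x$. For $m=\omega=1$ this is, up to a similarity of the plane and a shift of time, the flow
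\[
  (\cos x_2,\cos x_1)+\eps\cos t\,(\sin x_2,\sin x_1)
\]
considered in~\cite{BCVV95,LXY17}.

For $\kappa>0$, homogenization theory~\cite{BLP78,MK99} shows that $x_t$ behaves at long times like a Brownian motion with variance $2D\eff(\kappa)t$. The effective diffusivity is
\begin{equation}\label{eqnCell}
  D\eff(\kappa)=\kappa+\kappa\av{\abs{\grad\chi}^2},
  \qquad\text{where}\qquad
  \del_t\chi+v\cdot\grad\chi+\kappa\Delta\chi=-v_1 .
\end{equation}
The corrector $\chi$ is periodic in $x$ and $t$ with $\del_z\chi=0$ on the walls, and $\av{\cdot}$ is the space-time average.

For steady rolls $D\eff$ is of order $\sqrt\kappa$ (see~\cite{Childress79,RBDH87,FP94,Koralov04}). For oscillating rolls, experiments and simulations~\cite{SG88,BCVV95,LXY17} suggest that $D\eff$ approaches a positive, finite limit as $\kappa\to0$. This is known as \emph{residual diffusivity}, and a form of it has been proved for noisy Bernoulli maps~\cite{IyerNolen}. On the other hand, ballistic trajectories can make $D\eff$ as large as $1/\kappa$ (see~\cite{MBW96}), and this was seen numerically near certain resonant frequencies~\cite{CCMVV98}. To our knowledge the order of $D\eff$ has not been determined rigorously for~\eqref{eqnPsi} at any $\eps>0$. Our first result shows that the seemingly exceptional $1/\kappa$ behaviour is the generic one.

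\begin{theorem}\label{thmLong}
Let $\mc G$ be the set of $\eps\in(0,1)$ for which there exists $c>0$ such that
\begin{equation}\label{eqnMaximal}
  \frac c\kappa\leq D\eff(\kappa)\leq\kappa+\frac1\kappa\qquad\text{for all }\kappa>0 .
\end{equation}
\begin{enumerate}
\item Suppose that $m=2$ and $\omega>0$, or that $m=1$ and $\omega$ exceeds an absolute constant. Then there exists $\eps_0=\eps_0(\omega)>0$ such that $\mc G$ contains an open and dense subset of $(0,\eps_0)$.
\item Suppose that $m=1$ and $\omega>0$. Then there is a nonempty open interval $I$ such that $\mc G$ contains $e^{-k\pi/\omega}I$ for every integer $k\geq0$.
\end{enumerate}
For each of the amplitudes in (1) and (2), when $\kappa=0$ a set of particles of positive area travels with a nonzero asymptotic velocity.
\end{theorem}

Under the assumptions of (1), a finite residual diffusivity can thus occur only on a nowhere dense set of small amplitudes. We do not know the measure of that set, or the behaviour of $D\eff$ on it. The constant $c$ may be extremely small, so the theorem is compatible with a long plateau in numerical simulations.

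\subsection{The intermediate time behaviour.}

A \emph{fractional kinetic process} of index $\alpha$ is a process $\mc W(\mc E_t)$, where $\mc W$ is a standard Brownian motion and $\mc E$ is the inverse of an independent subordinator with Laplace exponent $q^\alpha$. Its density solves a heat equation with a Caputo time derivative of order $\alpha$. For steady cells and $\kappa>0$, the index is $1/2$ in the setting of~\cite{IN16,HIKNP18}, and Young, Pumir and Pomeau~\cite{YPP89} predicted $2/3$ for rigid walls.

Zaslavsky (see~\cite{Zaslavsky02}) proposed that fractional kinetics also describes transport in deterministic Hamiltonian systems. Limit laws of this kind are known for certain hyperbolic maps with an infinite invariant measure~\cite{Thomine14}. We are not aware of an earlier derivation from a smooth incompressible flow without noise. In the next theorem the only random quantity is the time of release.

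\begin{theorem}\label{thmFK}
Let $m=2$, $\kappa=0$ and $\omega>0$. Release a particle from $(0,\pi/2)$ at a time $t_0$ that is uniformly distributed on $[0,2\pi/\omega)$, and let $x(t)$ be its horizontal position at time $t_0+t$. If
\begin{equation}\label{eqnTRange}
  \eps^{-1/2}\ll T\leq\eps^{-1/2-1/400},
\end{equation}
then as $\eps\to0$ we have
\[
  \frac{x(Tt)}{(\eps T^2)^{1/6}}\longrightarrow\sqrt{\mc D}\;\mc W(\mc E_t)
\]
in law in $C[0,\infty)$, where $\mc W(\mc E_t)$ is the fractional kinetic process of index $2/3$.
\end{theorem}

The constant is $\mc D=\pi^2\nu c_*^{-1}(\pi\omega e^{-\omega}/\varpi^2)^{1/3}$. Here, with $J_0$ the Bessel function,
\begin{equation}\label{eqnConstants}
  \nu=\frac4\pi\int_0^\infty\frac{1-J_0(k)}{1+J_0(k)}\,\frac{dk}{k^2},\quad
  c_*=\Bigl(\frac43\Bigr)^{1/3}\frac{\Gamma(1/3)}{\Gamma(2/3)},\quad
  \varpi=\int_0^1\frac{2\,du}{\sqrt{1-u^4}} .
\end{equation}
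The lower limit in~\eqref{eqnTRange} is the time a particle needs to travel along one cell. We have not optimized the upper limit. The heuristics below suggest that the anomalous regime lasts until $T\approx1/\eps$, and we do not prove this.

\subsubsection{A heuristic explanation.}

Let $m=2$, and let $h=\sin x\,\sin^2z$ be the steady stream function. Each time a particle runs along a vertical cell boundary, $h$ changes by a multiple of $\eps\cos\theta$, where $\theta$ is the phase of the oscillation. The particle then creeps along a wall for a time of order $\abs h^{-1/2}$. When $h$ is of order $\eps$, a small change in one phase is thus amplified in the next by a factor of order $\eps^{-1/2}$. Successive phases should be nearly independent, so that $h/\eps$ performs a random walk.

In $n$ steps this walk changes sign about $\sqrt n$ times, and at each sign change the particle enters a neighbouring cell. The displacement is therefore of order $n^{1/4}$. The elapsed time is of order $\eps^{-1/2}n^{3/4}$, which gives the scaling in Theorem~\ref{thmFK}. The amplification disappears when $h\approx\eps^{2/3}$, a level reached at time $1/\eps$.

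\subsubsection{The critical phases and the idea behind a rigorous proof.}

The description above is the separatrix map~\cite{Chirikov79,PT07}. We justify it by parametrizing a piece of trajectory by its initial and final \emph{times}. In these variables the errors are analytic on a domain of fixed size, so one estimate controls all their derivatives. We then obtain independence of the phases by following expanding curves, as was done for the standard map in~\cite{BDZ20}.

The amplification fails at the critical phases, where $\sin\theta=0$. These are rarely met on intermediate time scales. On long time scales they dominate, because they create stable islands that travel down the strip. The link between travelling islands and homoclinic tangencies is familiar~\cite{RZ99}, and our task is to show that suitable tangencies occur for a \emph{dense} set of amplitudes.

Duarte~\cite{Duarte94} proved such a statement for the standard map using thick horseshoes and Newhouse's gap lemma~\cite{Newhouse79}. This does not apply directly here. A horseshoe confined to a bounded range of $h/\eps$ must exclude half of all phases at the end of that range, and so we can not make it thick. Instead we code trajectories as in the anti-integrable limit~\cite{AA90}, and adjust the past and the future of a trajectory alternately. A feedback rule makes each adjustment act on precisely the scales that the other one misses. This is in the spirit of the criterion of Moreira and Yoccoz~\cite{MY01} for stable intersections of Cantor sets.

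\subsection{Plan of this paper.}

In Section~\ref{sxnMain} we prove both theorems, assuming five lemmas. The first describes the motion from one cell boundary to the next, and is proved in Section~\ref{sxnPass}. Section~\ref{sxnRandom} contains the two lemmas needed for Theorem~\ref{thmFK}, and Section~\ref{sxnTangency} the two needed for Theorem~\ref{thmLong}.

\section{Proof of the main theorems.}\label{sxnMain}

Both proofs rest on a description of the noiseless trajectories near the cell boundaries, which we give first. Unless stated otherwise, constants may depend on $\omega$.

\subsection{Passes between cell boundaries.}

Define $\eta$ by $d\eta=-dz/\sin^mz$, with $\eta=0$ on the midline $z=\pi/2$, and put $w(\eta)=\sin^mz$. When $\kappa=0$, equation~\eqref{eqnSDE} becomes
\begin{equation}\label{eqnODE}
  \dot\eta=\del_xf,\qquad\dot x=-\frac{w'(\eta)}{w(\eta)}\,f .
\end{equation}
This system is invariant under $(x,\eta)\mapsto(x+\pi,-\eta)$. If a trajectory crosses the midline at time $t$ at the point $x=k\pi+\xi$, with $k\in\Z$ and $\abs\xi<1$, we record the pair $(\theta,\xi)$, where $\theta=\omega t$. By the symmetry, the value of $k$ plays no role in what happens next. A \emph{pass in direction} $\sigma\in\{\pm1\}$ is a piece of trajectory between two consecutive midline crossings that takes $k$ to $k+\sigma$.

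We need the functions
\[
  \mu_\pm(\theta)=-\int_0^\infty w'(s)\sin(\theta\pm\omega s)\,ds .
\]
Integration by parts gives $\mu_+-\mu_-=M\cos\theta$, where $M=\omega\int_\R w(s)\cos\omega s\,ds$. The following table lists $w$ and $M$, and defines $E$, $p$ and $K$.
\[
\begin{array}{c|ccccc}
 & w(\eta) & M & E(s) & p & K\\ \hline
 m=1 & \sech\eta & \pi\omega\sech(\pi\omega/2) & 4e^{-s/2} & 1 & 2\omega\\[2pt]
 m=2 & (1+\eta^2)^{-1} & \pi\omega e^{-\omega} & \varpi^2/s^2 & 3/2 & \varpi\omega/(2\sqrt{\eps M})
\end{array}
\]
To leading order, a steady pass of duration $s$ lies on the level $E(s)$ of the stream function. Set
\begin{equation}\label{eqnY}
  Y(s)=\frac{E(s/\omega)}{\eps M},\qquad\text{so that}\qquad Y'=-\frac{Y^p}K,
\end{equation}
and let $\gamma=\eps^{1/50}$.

\begin{lemma}\label{lmaPass}
Let $\eps$ be sufficiently small. For every $\sigma\in\{\pm1\}$ and all $\theta<\theta'$ with $\gamma\leq Y(\theta'-\theta)\leq1/\gamma$, there is a pass in direction $\sigma$ from $(\theta,\xi)$ to $(\theta',\xi')$, where
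\[
  \sin\xi=\eps\bigl(Ma^\sigma(\theta,\theta')-\mu_+(\theta)\bigr),\qquad
  \sin\xi'=-\eps\bigl(Mb^\sigma(\theta,\theta')+\mu_-(\theta')\bigr).
\]
During the pass $x$ changes by at most $2\pi$. The functions $a^\sigma$ and $b^\sigma$ are real analytic, are unchanged when $2\pi$ is added to both arguments, and satisfy
\begin{equation}\label{eqnAB}
  a^\sigma-\sigma Y(\theta'-\theta)=O(\eps^{3/4}),\qquad
  b^\sigma-\sigma Y(\theta'-\theta)=O(\eps^{3/4}).
\end{equation}
These bounds remain true after any fixed number of the operators $\del_\theta$, $\del_{\theta'}$ and $\eps\del_\eps$ are applied to the left hand sides.
\end{lemma}

Consecutive passes from Lemma~\ref{lmaPass} join into a trajectory if and only if
\begin{equation}\label{eqnOrbit}
  a^{\sigma_n}(\theta_n,\theta_{n+1})+b^{\sigma_{n-1}}(\theta_{n-1},\theta_n)=\cos\theta_n .
\end{equation}
We call $u_n=\sigma_nY(\theta_{n+1}-\theta_n)$ the \emph{energy} of the $n^\text{th}$ pass.

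\subsection{The fractional kinetic limit.}

Let $m=2$, and let $\Theta_0,\Theta_1,\dots$ be independent and uniform on $[0,2\pi)$. Replacing the phases in~\eqref{eqnOrbit} by these variables, and dropping the errors, gives the Markov chain
\[
  U_0=\frac{\mu_+(\Theta_0)}M,\qquad U_n=\cos\Theta_n-U_{n-1}.
\]
The next lemma justifies this replacement.

\begin{lemma}\label{lmaCoupling}
Let $N=\lfloor\eps^{-1/200}\rfloor$. The trajectory in Theorem~\ref{thmFK} can be coupled with $U$ so that the following holds with probability $1-O(\eps^{1/200})$. The trajectory begins with $N$ passes from Lemma~\ref{lmaPass}, and $u_n=(1+O(\eps^{1/20}))U_n$ for all $n<N$.
\end{lemma}

To describe the limit of the chain, let $\mc B$ be a Brownian motion with variance $t/2$, independent of $\mc W$. Let $L_t$ be the density at $0$ of its occupation measure up to time $t$, and let $\mc A_t=\int_0^t\abs{\mc B_s}^{-1/2}\,ds$.

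\begin{lemma}\label{lmaChain}
As $n\to\infty$,
\[
  \Bigl(n^{-1/4}\sum_{j<nt}\sign U_j,\ n^{-3/4}\sum_{j<nt}\abs{U_j}^{-1/2}\Bigr)
  \longrightarrow\bigl(\sqrt\nu\,\mc W(L_t),\ \mc A_t\bigr)
\]
in law, locally uniformly in $t$. Moreover, $c_*L\circ\mc A^{-1}$ is the inverse of a subordinator with Laplace exponent $q^{2/3}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thmFK}]
Put $n=(\eps MT^2/\varpi^2)^{2/3}$. By~\eqref{eqnTRange} we have $n\to\infty$ and $n/N\to0$. On the event in Lemma~\ref{lmaCoupling}, the first $k\leq N$ passes take a total time
\[
  \frac\varpi{\sqrt{\eps M}}\sum_{j<k}\abs{u_j}^{-1/2}
  =(1+o(1))\,T\,n^{-3/4}\sum_{j<k}\abs{U_j}^{-1/2}.
\]
During the next pass, $x$ is within a bounded distance of $\pi\sum_{j<k}\sign U_j$. The process $\mc A$ is continuous and strictly increasing to infinity, so inversion and composition are continuous at the limit in Lemma~\ref{lmaChain}. Consequently
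\[
  n^{-1/4}x(Tt)\longrightarrow\pi\sqrt\nu\,\mc W\bigl(L(\mc A^{-1}(t))\bigr).
\]
The right hand side has the law of $\pi\sqrt{\nu/c_*}\,\mc W(\mc E_t)$. Since $n^{1/4}=(\eps MT^2/\varpi^2)^{1/6}$, the theorem follows.
\end{proof}

\subsection{The effective diffusivity.}

Let $F(\theta,\xi)=(\theta',\xi')$, with phases taken modulo $2\pi$, be the map from the start of a pass in Lemma~\ref{lmaPass} to its end. By~\eqref{eqnAB} we have $\del_{\theta'}a^\sigma\neq0$, so $F$ is defined on an open set. It is analytic there, jointly with $\eps$. Its square is a Poincar\'e map of an incompressible flow. Hence $F^2$ preserves orientation and the flux measure $\del_xf\,d\xi\,d\theta$, which is the standard area in the coordinates $(\theta,f)$.

We say that a one parameter family of maps has a \emph{generic tangency} at a given parameter if the stable and unstable manifolds of a hyperbolic fixed point have a quadratic tangency, which splits with nonzero speed as the parameter varies. The main step is the following lemma.

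\begin{lemma}\label{lmaTangency}
Under the assumptions of Theorem~\ref{thmLong}(1) there exists $\eps_0>0$ such that $F$ has a generic tangency for a dense set of $\eps\in(0,\eps_0)$. The fixed point is a pass to the right, and the homoclinic orbit contains exactly one pass to the left.
\end{lemma}

For the second part of the theorem we use the maps
\[
  F_c(\theta,y)=\bigl(\theta-2\omega\ln(y'/c),\ y'\bigr),\qquad\text{where }y'=\cos\theta-y>0 .
\]

\begin{lemma}\label{lmaLimitMap}
For every $\omega>0$ the family $F_c$ has a generic tangency at some $c>0$.
\end{lemma}

Call an elliptic periodic orbit \emph{non-degenerate} if its multipliers are not roots of unity of order at most $4$, and its first Birkhoff coefficient is nonzero. Such an orbit persists under area preserving perturbations that are small in $C^4$. We use two published results.

\begin{enumerate}
\item[(A)] (See~\cite{MR97,GG09}.) Suppose a smooth family $G_\mu$ of area and orientation preserving maps has a generic tangency at $\mu=0$. Then there are $\mu_k\to0$ such that $G_{\mu_k}$ has a non-degenerate elliptic periodic orbit. These orbits follow the homoclinic orbit once and spend their remaining time near the fixed point, and their periods tend to infinity.
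\item[(B)] (See~\cite{Poschel82,Lazutkin93}.) Every neighbourhood of a non-degenerate elliptic fixed point of a smooth area preserving map contains an annulus around that point with the following property. It has $C^1$ coordinates $(r,\vartheta)$, and there is a compact set $\mc C$ of positive measure such that the circle $\{r=r_0\}$ is invariant for every $r_0\in\mc C$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmLong}]
Let $\mc G_0$ be the set of $\eps$ for which $F^2$ has a non-degenerate elliptic periodic orbit making more passes to the right than to the left. This set is open. In case (1), Lemma~\ref{lmaTangency} and (A), applied to $F^2$, show that it is dense in $(0,\eps_0)$.

In case (2), let $\eps=4e^{-k\pi/\omega}/(cM)$, so that $Y(s+2\pi k)=ce^{-s/2\omega}$. Replace $\xi$ by the coordinate $y$ defined by $\sin\xi=-\eps(My+\mu_-(\theta))$. For passes to the right, $F$ is then determined by
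\[
  a^+(\theta,\theta')=\cos\theta-y,\qquad y'=b^+(\theta,\theta').
\]
By Lemma~\ref{lmaPass}, $F$ converges to $F_c$ as $k\to\infty$, with all derivatives and locally uniformly in $(\theta,y,c)$. By Lemma~\ref{lmaLimitMap} and (A), the map $F_c^2$ has a non-degenerate elliptic periodic orbit for all $c$ in some compact interval. Hence the corresponding amplitudes belong to $\mc G_0$ for all large $k$.

It remains to prove the conclusions for $\eps\in\mc G_0$. Suppose the elliptic orbit has minimal period $q$ and moves a distance $2\pi l\neq0$ in each period. Apply (B) to $F^{2q}$, and let $\zeta_0$ be the function whose value at a point is the measure of the set of $r_0\in\mc C$ whose circle encloses that point. This function is Lipschitz, nonnegative and not identically zero. It is invariant under $F^{2q}$, and is supported in a small invariant disc. All trajectories through this disc have a nonzero asymptotic velocity, which proves the last assertion of the theorem.

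Modulo the periods in $x$ and $t$, these trajectories fill a solid torus. Extend $\zeta_0$ to be constant along them, and zero elsewhere. This gives a periodic Lipschitz function $\zeta$ with $\del_t\zeta+v\cdot\grad\zeta=0$. Let $\mathfrak m$ be the flux measure. Integrating first along trajectories, we see that $\av{v_1\zeta}$ is a positive multiple of
\[
  \int\zeta_0\,\bigl(2\pi l+\xi\circ F^{2q}-\xi\bigr)\,d\mathfrak m=2\pi l\int\zeta_0\,d\mathfrak m\neq0 .
\]
Multiplying the cell problem in~\eqref{eqnCell} by $\zeta$ gives $\kappa\av{\grad\chi\cdot\grad\zeta}=\av{v_1\zeta}$, and so
\[
  D\eff(\kappa)\geq\frac{\av{v_1\zeta}^2}{\kappa\av{\abs{\grad\zeta}^2}} .
\]
Multiplying it by $\chi$ instead gives $\kappa\av{\abs{\grad\chi}^2}=-\av{\psi\,\del_z\chi}$. Thus $\kappa^2\av{\abs{\grad\chi}^2}\leq\av{\psi^2}\leq1$, which completes the proof of~\eqref{eqnMaximal}.
\end{proof}

\section{The passage from one cell boundary to the next.}\label{sxnPass}

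This section contains the proof of Lemma~\ref{lmaPass}. We start from the middle of a pass and integrate in both directions. We do this for complex data, so that the bounds on derivatives follow from Cauchy's estimates.

\begin{proof}[Proof of Lemma~\ref{lmaPass}]
Write $f=\alpha(t)\sin x+\beta(t)\cos x$. When $\im t$ is bounded, we have $\alpha=1+O(\eps^2)$ and $\beta=\eps\sin\omega t+O(\eps^3)$. The function $\alpha$ is even, and $\beta$ is odd, both in $t$ and in $\eps$. Hence~\eqref{eqnODE} is invariant under each of
\begin{equation}\label{eqnSymmetries}
  (x,t)\mapsto(\pi-x,-t)\qquad\text{and}\qquad(x,\eps)\mapsto(-x,-\eps).
\end{equation}
Along trajectories, $h=w(\eta)\sin x$ satisfies
\begin{equation}\label{eqnHDot}
  \dot h=-w'(\eta)\,\beta(t).
\end{equation}
When $\eps=0$, the duration of a pass on the level $h>0$ is
\[
  \tau(h)=2\int_0^{w^{-1}(h)}\frac{d\eta}{\sqrt{1-h^2/w^2}} .
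\]
This is a complete elliptic integral. It equals $2\ln(4/h)+O(h^2\ln h)$ if $m=1$, and $\varpi h^{-1/2}(1+O(h))$ if $m=2$. These expansions also hold for small complex $h$ in a sector around the positive axis.

Fix a real $s_0$ for which $e=E(s_0)$ lies between constant multiples of $\eps\gamma$ and $\eps/\gamma$. Let $r>0$ be a small absolute constant, and take complex $s_*$ and $t_*$ with $\abs{s_*-s_0}\leq r$ and $\abs{\im t_*}\leq r$. We also let the amplitude range over a complex disc of radius $\eps/2$ centred at $\pm\eps$. Consider the solution that has $x=\pi/2$, $h=h_*=E(s_*)$ and $\re\eta>0$ at time $t_*$. We follow it to the midline in two stages, and compare it with the steady solution that has the same data.

In the first stage we use $x\in[\pi/2,3\pi/4]$ as the independent variable:
\[
  \frac{dh}{dx}=\frac{h\beta}{f\sin x},\qquad
  \frac{dt}{dx}=-\frac w{w'f},\qquad w(\eta)=\frac h{\sin x}.
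\]
Let $\eta_1$ be the value of $\eta$ at the end of this stage. In the second stage we use $\eta$, on the straight segment from $\eta_1$ to $0$:
\[
  \frac{dh}{d\eta}=-\frac{w'\beta}{\del_xf},\qquad
  \frac{dt}{d\eta}=\frac1{\del_xf},\qquad
  \sin x=\frac hw,\qquad\cos x=-\sqrt{1-h^2/w^2}.
\]

For the steady solution, $\im\eta=O(r)$ throughout. If $r$ is small, then $\abs{h_*/w}\leq3/4$ in the second stage. Moreover $\im t$ is bounded. In the first stage this holds because $w/w'$ has a bounded derivative. In the second stage, for $m=1$ it holds because $\int\abs{h_*/w}^2\abs{d\eta}$ is bounded. For $m=2$ it holds because $\eta$ and $h_*/w$ have argument $O(1/s_0)$, and the segment has length $O(s_0)$.

For the perturbed solution we argue by continuity. We assume that $\im t$ is bounded and that $\abs{h/w}\leq4/5$ in the second stage. Since $\eps s_0\to0$, the estimates below show that these conditions never fail.

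In the first stage $h=h_*(1+O(\eps))$. Thus $dt/dx$ differs from its steady value by a factor $1+O(\eps)$, and both $t$ and $\eta_1$ differ from their steady values by $O(\eps s_0)$. In the second stage, integrating the equation for $h$ gives $\abs{h-h_*}\leq C\eps\abs{w(\eta)}$. Therefore
\begin{equation}\label{eqnFx}
  \del_xf=-\sqrt{1-h_*^2/w^2}+O(\eps),
\end{equation}
and the solution reaches the midline at a time
\begin{equation}\label{eqnTime}
  t'=t_*+\tfrac12\tau(h_*)+O(\eps s_0)=t_*+\tfrac12s_*+O\bigl((\eps+e)s_0\bigr).
\end{equation}

We now compute $h(t')$. By~\eqref{eqnFx}, in the second stage
\[
  \abs{\del_xf+1}+\abs{t(\eta)-(t'-\eta)}\leq C(1+\abs\eta)\bigl(\eps+e^2\abs w^{-2}\bigr).
\]
Replacing $\del_xf$ by $-1$ and $\beta$ by $\eps\sin\omega(t'-\eta)$ in the equation for $h$ therefore causes an error of at most
\[
  C\eps\int\abs{w'}\min\bigl\{1,\ (1+\abs\eta)(\eps+e^2\abs w^{-2})\bigr\}\abs{d\eta}
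  \leq C\eps(\eps+e^{4/5}).
\]
To obtain the last inequality, split the integral at the point where $\abs w=e^{4/5}$, and note that $\abs\eta\leq Ce^{-2/5}$ there. Moving the contour to the real axis and extending it to infinity costs $O(\eps e)$. Since $e^{4/5}\leq\eps^{3/4}$, we conclude that
\[
  h(t')=h_*+\eps\mu_-(\omega t')+O(\eps^{7/4}).
\]
By the first symmetry in~\eqref{eqnSymmetries}, the backward solution reaches the midline at a time $t=t_*-\frac12s_*+O((\eps+e)s_0)$, with
\[
  h(t)=h_*-\eps\mu_+(\omega t)+O(\eps^{7/4}).
\]

The map $(t_*,s_*)\mapsto(t,t')$ is holomorphic. By~\eqref{eqnTime} and its backward analogue, it is uniformly close to an invertible linear map. Hence it has a unique holomorphic inverse on polydiscs of a fixed radius around real points. This inverse is real for real data, and in that case our solution is a pass to the right. Further,
\[
  \abs{h_*-E(t'-t)}\leq C\abs{E'(s_0)}(\eps+e)s_0\leq Ce(\eps+e)\abs{\ln e}=O(\eps^{7/4}).
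\]
Since $h(t)=\sin\xi$ and $h(t')=-\sin\xi'$, this proves~\eqref{eqnAB} for $\sigma=1$ on complex neighbourhoods of fixed size. Cauchy's estimates give the bounds on derivatives, and periodicity follows from uniqueness. The case $\sigma=-1$ follows from the second symmetry in~\eqref{eqnSymmetries}.
\end{proof}

\section{The random phase approximation.}\label{sxnRandom}

In this section $m=2$. We first couple the trajectory with the chain $U$, and then find the scaling limit of the chain.

\subsection{The independence of the phases.}

When $\gamma\leq Y\leq1/\gamma$, equation~\eqref{eqnY} gives
\begin{equation}\label{eqnYPrime}
  c\,\eps^{0.53}\leq\abs{Y'}\leq C\eps^{0.47}
  \qquad\text{and}\qquad\abs{Y''/Y'}\leq C\eps^{0.49}.
\end{equation}
In particular, the errors in~\eqref{eqnAB} are much smaller than $\abs{Y'}$.

\begin{proof}[Proof of Lemma~\ref{lmaCoupling}]
Divide $\R/2\pi\Z$ into $\lceil\eps^{-1/10}\rceil$ equal arcs. For $n\leq N$ we construct families $\mc P_n$ of disjoint intervals of initial phases $\theta_0$. We start with $\mc P_0=\{[0,2\pi)\}$, and each member of $\mc P_{n+1}$ will lie in a member of $\mc P_n$. On each $J\in\mc P_n$ the following will hold.
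\begin{enumerate}
\item[(a)] The trajectory begins with $n$ passes from Lemma~\ref{lmaPass}, whose directions are constant on $J$. For $k<n$ the phase $\theta_k$ stays in a single arc.
\item[(b)] The map $\theta_0\mapsto\theta_n$ is a diffeomorphism from $J$ onto a full period $2\pi[j,j+1)$. The ratio of any two values of its derivative is at most $(1+C\eps^{1/5})^n$.
\item[(c)] If $n\geq1$, then $\abs{d\theta_{n-1}/d\theta_n}\leq1$.
\end{enumerate}

Let $J\in\mc P_n$ with $1\leq n<N$, and use $\theta_n$ as the coordinate on $J$. By (b), its conditional density is uniform up to a factor $1+O(N\eps^{1/5})$. The next pass is found by solving
\begin{equation}\label{eqnNext}
  a^\sigma(\theta_n,\theta_{n+1})=\Phi(\theta_n),
  \qquad\text{where }\Phi=\cos\theta_n-b^{\sigma_{n-1}}(\theta_{n-1},\theta_n).
\end{equation}
By (c) and~\eqref{eqnYPrime}, the last term has derivative $O(\eps^{0.47})$. Hence the set where $\abs\Phi<2\gamma$ is covered by a bounded number of intervals of total length $O(\sqrt\gamma)$. Discard these intervals, and also those where $\abs{\sin\theta_n}<\eps^{1/10}$.

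The modulus of the energy grows by at most $2$ in each pass, so $\abs\Phi\leq CN\leq1/(2\gamma)$. Thus on each remaining interval~\eqref{eqnNext} has a unique solution, with $\sigma=\sign\Phi$, and
\begin{equation}\label{eqnExpansion}
  \abs[\Big]{\frac{d\theta_{n+1}}{d\theta_n}}
  =\frac{\abs{\sin\theta_n}+O(\eps^{0.47})}{\abs{Y'(\theta_{n+1}-\theta_n)}+O(\eps^{3/4})}
  \geq c\,\eps^{-0.37}.
\end{equation}
Cut these intervals at the points where $\theta_{n+1}\in2\pi\Z$. The pieces have length $O(\eps^{0.37})$. Discard those that do not cover a full period of $\theta_{n+1}$, and those that contain an endpoint of an arc. The remaining pieces are the members of $\mc P_{n+1}$ in $J$.

On each piece, the numerator in~\eqref{eqnExpansion} varies by a factor $1+O(\eps^{0.27})$, and the denominator by a factor $1+O(\eps^{0.22})$. This gives (b) for $n+1$, and (a) and (c) hold by construction. The step $n=0$ is the same with $\Phi=\mu_+/M$, which is a sinusoid of nonzero amplitude.

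At each step we discard a fraction $O(\eps^{1/100})$ of $J$. So, conditionally on $J$, the arc containing $\theta_n$ is uniformly distributed up to an error $O(\eps^{1/100})$ in total variation, where the discarded part is counted as error. The arcs containing the earlier phases are determined by $J$. Consequently we can couple the trajectory with $(\Theta_n)$ so that, with probability $1-O(N\eps^{1/100})$, nothing is discarded and $\theta_n$ and $\Theta_n$ lie in the same arc for all $n<N$.

On this event~\eqref{eqnAB} and~\eqref{eqnOrbit} give $\abs{u_n-U_n}\leq CN\eps^{1/10}$. Since $\abs{u_n}\geq\gamma$, the lemma follows.
\end{proof}

\subsection{The scaling limit of the chain.}

The process $S_j=(-1)^jU_j$ is a random walk. Its step distribution $\lambda$ is the law of $\cos\Theta_1$, which is symmetric, and has variance $1/2$ and characteristic function $J_0$. Since $J_0\in L^3$, the local limit theorem for densities applies~\cite[XV.5]{Feller}. Thus for $j\geq3$ the density of $\lambda^{*j}$ is at most $Cj^{-1/2}$, and after diffusive rescaling these densities converge uniformly to a Gaussian. The proof below follows the usual martingale approach to additive functionals.

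\begin{proof}[Proof of Lemma~\ref{lmaChain}]
We begin by writing the displacement as a martingale plus a bounded term. The function $1+J_0$ has no zeros in a strip around the real axis. By Wiener's lemma in a weighted algebra, $\delta_0+\lambda$ has a convolution inverse with exponential tails. Define
\[
  g=\tfrac12\sign+\tfrac12(\delta_0+\lambda)^{-1}*(\sign-\lambda*\sign).
\]
Then $g$ is bounded and odd, $g-\frac12\sign$ decays exponentially, and $g+\lambda*g=\sign$. It follows that $\E(g(U_{j+1})\mid U_j)=g(U_j)-\sign U_j$, and so
\[
  \mc M_n=g(U_n)-g(U_0)+\sum_{j<n}\sign U_j
\]
is a martingale with bounded increments. The conditional variance of $\mc M_{j+1}-\mc M_j$ is $V(S_j)$, where $V=\lambda*g^2-(\lambda*g)^2$ is even and decays exponentially. As $g^2-\frac14$ is integrable, Parseval's identity gives
\[
  \int V=\int\bigl(g^2-(\lambda*g)^2\bigr)=\int(g-\lambda*g)\sign
  =\frac1{2\pi}\int_\R\frac{1-J_0}{1+J_0}\,\frac{4\,dk}{k^2}=\nu .
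\]

Next we claim that
\begin{equation}\label{eqnLocalTime}
  n^{-1/2}\Bigl(S_{\lfloor nt\rfloor},\ \sum_{j<nt}V(S_j)\Bigr)\longrightarrow(\mc B_t,\ \nu L_t).
\end{equation}
Let $V_0=\lambda*\abs{\,\cdot\,}-\abs{\,\cdot\,}$, which is supported in $[-1,1]$ and has integral $1/2$. The process
\[
  \abs{S_n}-\abs{S_0}-\sum_{j<n}V_0(S_j)-\sum_{j<n}(S_{j+1}-S_j)\sign S_j
\]
is a martingale whose increments are bounded, and vanish when $\abs{S_j}>1$. Its variance is therefore $O(\sqrt n)$. After rescaling, the last sum converges jointly with $S$ to $\int\sign\mc B\,d\mc B$. (Approximate $\sign$ by continuous functions, and use the density bound.) Tanaka's formula now gives~\eqref{eqnLocalTime} with $V_0$ and $1/2$ in place of $V$ and $\nu$.

The function $R=V-2\nu V_0$ is bounded and integrable, with integral zero. By the local limit theorem, $\E\abs{R(S_j)}=O(j^{-1/2})$ and $\sup\abs{\lambda^{*j}*R}=o(j^{-1/2})$. Expanding the square gives $\E(\sum_{j<n}R(S_j))^2=o(n)$. Since the sums of $V$ and $V_0$ are monotone in time, \eqref{eqnLocalTime} follows.

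Now consider the martingales $n^{-1/2}S_{\lfloor nt\rfloor}$ and $n^{-1/4}\mc M_{\lfloor nt\rfloor}$. Their jumps tend to zero uniformly, and their brackets converge to $t/2$ and $\nu L_t$. Their mixed bracket is at most $n^{-3/4}\sum_{j<nt}V(S_j)^{1/2}$, which has expectation $O(n^{-1/4})$. The pair is therefore tight, and each limit point is a pair of orthogonal continuous martingales with brackets $t/2$ and $\nu L_t$ (see~\cite[Chapters VI and IX]{JS03}). By Knight's theorem~\cite[V.1]{RY99}, it has the form $(\mc B,\sqrt\nu\,\mc W(L))$ with $\mc W$ independent of $\mc B$.

To treat the second sum in the lemma, fix $\delta>0$. If $\abs{S_j}$ is replaced by $\max\{\abs{S_j},\delta\sqrt n\}$, this sum becomes a continuous functional of the rescaled walk. By the density bound, the terms with $j\geq3$ change by at most $C\sqrt{\delta t}$ in total, in expectation. The first three terms are finite almost surely. Sending $\delta\to0$ proves the joint convergence.

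Finally, $L\circ\mc A^{-1}$ is the inverse of the subordinator $\mc A\circ L^{-1}$. By the It\^o--Tanaka formula, the Laplace exponent of this subordinator is $-\varphi'(0)/(2\varphi(0))$, where $\varphi$ is the decaying solution of $\frac14\varphi''=qu^{-1/2}\varphi$ on $(0,\infty)$. In terms of the modified Bessel function, $\varphi(u)=\sqrt u\,K_{2/3}(\frac83\sqrt q\,u^{3/4})$. Expanding at $u=0$ shows that the exponent is $c_*q^{2/3}$.
\end{proof}

\section{The homoclinic tangencies.}\label{sxnTangency}

It remains to prove Lemmas~\ref{lmaTangency} and~\ref{lmaLimitMap}. Until Section~\ref{sxnFree}, the notation $o(1)$ refers to the limit $\eps\to0$ if $m=2$, and to $\eps\to0$ followed by $\omega\to\infty$ if $m=1$. In both cases $K\to\infty$, and the errors in~\eqref{eqnAB} are $o(1/K)$. All estimates are uniform in the index $n$ and in the codes defined below, and $C$ denotes an absolute constant.

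\subsection{The coding of trajectories.}

Let $\delta=10^{-8}$. A \emph{code} is a sequence of signs $\sigma_n$ and real numbers $s_n$, indexed by $n\in\Z$, whose \emph{digits} $\bar u_n=\sigma_nY(s_n)$ satisfy
\[
  \frac\delta2\leq\abs{\bar u_n}\leq2\quad\text{for all }n,\qquad
  \abs{\bar u_{n-1}+\bar u_n}\leq0.995\quad\text{for }n\neq0 .
\]
A digit is \emph{integral} if $s_n\in2\pi\Z$. By~\eqref{eqnY}, consecutive integral values near $u$ are a distance $(2\pi+o(1))\abs u^p/K$ apart.

For $\phi_n\in[-\pi,\pi]$ let
\[
  a_n=a^{\sigma_n}(\phi_n,\phi_{n+1}+s_n),\qquad b_n=b^{\sigma_n}(\phi_n,\phi_{n+1}+s_n).
\]
By Lemma~\ref{lmaPass} both equal $\bar u_n+O(1/K)$. Their first partial derivatives have modulus $(1+o(1))\abs{\bar u_n}^p/K$, and their second derivatives are $o(1/K)$. Consider the equations
\begin{equation}\label{eqnCode}
  \cos\phi_n=a_n+b_{n-1}.
\end{equation}
If all digits are integral, these are the equations~\eqref{eqnOrbit}, with $\theta_n\equiv\phi_n$ modulo $2\pi$.

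Fix $\phi_0\in[-1,1]$. The map $(\phi_n)\mapsto(\arccos(a_n+b_{n-1}))$, with $n\neq0$, is a contraction in the supremum norm with constant $C/K$. Hence~\eqref{eqnCode} for $n\neq0$ has a unique solution with $\phi_n\in(0,\pi)$. It depends smoothly on the data, and $\sin\phi_n$ is bounded below. The equations with $n>0$ and with $n<0$ are independent of each other. Since each equation involves only neighbouring indices, a change in the $j^\text{th}$ one moves $\phi_n$ by $O((C/K)^{\abs{n-j}})$.

The remaining equation is $\Sigma(\phi_0)=0$, where
\[
  \Sigma(\phi_0)=\cos\phi_0-a_0-b_{-1}=\cos\phi_0-\bar u_0-\bar u_{-1}+O(1/K).
\]
This estimate holds in $C^2$. So $\Sigma''\leq-1/2$, and $\Sigma$ has a unique interior maximum, whose value we denote by $\Lambda$. A tangency will correspond to $\Lambda=0$.

We need to know how $\Lambda$ depends on each digit. For $n\geq0$ write $u_n^+=\bar u_n$ for the digits of the future, $u_n^-=\bar u_{-1-n}$ for those of the past, and $\phi_n^\pm=\phi_{\pm n}$.

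\begin{lemma}\label{lmaSensitivity}
There are numbers $\Pi_n^\pm>0$, depending only on $u_0^\pm,\dots,u_{n-1}^\pm$, such that $\Pi_0^\pm=1$ and
\[
  \abs[\Big]{\frac{\del\Lambda}{\del u_n^\pm}}=(1+o(1))\frac{\Pi_n^\pm}{\sin\phi_n^\pm},\qquad
  \Pi_{n+1}^\pm=(1+o(1))\frac{\Pi_n^\pm\abs{u_n^\pm}^p}{K\sin\phi_n^\pm}.
\]
When $n=0$ the sines are omitted.
\end{lemma}

\begin{proof}
We treat the future. The past is the same with the roles of $a$ and $b$ exchanged. Let a dot denote $\del/\del s_n$ at fixed $\phi_0$. Since $\Lambda$ is a maximum, $\del\Lambda/\del s_n=-\dot a_0$, evaluated at the maximizer. The case $n=0$ follows at once, with $\Pi_1^+=\abs{u_0^+}^p/K$.

Let $n\geq1$, and differentiate the equations~\eqref{eqnCode} with indices $1,\dots,n$ in turn. This gives $\dot\phi_j=-q_j\dot\phi_{j+1}$ for $1\leq j<n$, and $\dot\phi_n=-q_n(1+\dot\phi_{n+1})$, where
\[
  q_0=0,\qquad
  q_j=\frac{\del_2a_j}{\sin\phi_j+\del_1a_j+\del_2b_{j-1}-q_{j-1}\del_1b_{j-1}} .
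\]
By induction $\abs{q_j}=(1+o(1))\abs{\bar u_j}^p/(K\sin\phi_j)$, and the contraction gives $\dot\phi_{n+1}=O(1/K)$. Put $\Pi_n=\abs{\del_2a_0}\prod_{j=1}^{n-1}\abs{q_j}$. Then
\[
  \abs{\dot a_0}=\abs{\del_2a_0\,\dot\phi_1}=(1+o(1))\,\Pi_n\abs{q_n}.
\]
Dividing by $\abs{Y'(s_n)}$, we obtain both formulas with $\Pi_n$ in place of $\Pi_n^+$.

It remains to check that $\Pi_n$ changes only by a factor $1+o(1)$ when we vary $\phi_0$ and the digits with index at least $n$. Under such a variation, $\phi_j$ moves by $O((C/K)^j+(C/K)^{n-j})$ for $1\leq j<n$. The sum of these changes is $O(1/K)$. Now $\ln\abs{q_j}$ is a Lipschitz function of $\phi_j$, with a bounded constant. As a function of $\phi_{j-1}$, $\phi_{j+1}$ and $\ln\abs{q_{j-1}}$, it has Lipschitz constant $o(1)$. The same is true of $\ln\abs{\del_2a_0}$ as a function of $\phi_0$ and $\phi_1$. Summing over $j$ shows that $\ln\Pi_n$ changes by $o(1)$. For $n\geq2$ we may thus define $\Pi_n^+$ as the value of $\Pi_n$ for any one completion of $u_0^+,\dots,u_{n-1}^+$.
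\end{proof}

\subsection{The alternating adjustment.}

Define the three windows
\[
  I_k=[10^{-k},\,2\cdot10^{-k}],\qquad k=1,2,3,
\]
and let $u_*$ be the integral value nearest to the centre of $I_2$.

\begin{lemma}\label{lmaSmall}
There are codes with arbitrarily small $\abs\Lambda$ that have the following properties. All digits are integral, all but finitely many equal $u_*$, and exactly one is negative. Moreover $\bar u_{-1}+\bar u_0=1+O(1/K)$, and $\abs{\bar u_{n-1}+\bar u_n}\leq0.99$ for $n\neq0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lmaSensitivity} provides the following operation, which we call \emph{adjusting} a digit. Let $n\geq1$. Suppose $u_n^\pm$ is the integral value nearest the centre of one of the windows (or of its negative), and $\abs\Lambda\leq10^{-4}\Pi_n^\pm$. Since $\Lambda$ is monotone in $u_n^\pm$, it vanishes at a point well inside that window. Rounding to the nearest integral value then leaves
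\[
  \abs\Lambda\leq(\pi+o(1))\Pi_{n+1}^\pm\leq4\Pi_{n+1}^\pm .
\]

To start, let $u_1^+=-u_*$, let all other digits with $n\geq1$ equal $u_*$, and let $u_0^-$ be the integral value nearest $3\delta/2$. As $\Lambda=1-u_0^+-u_0^-+O(1/K)$, there is an integral $u_0^+\in[1-2\delta,1-\delta]$ for which $\abs\Lambda\leq C/K$. We can then choose an integral $u_0^-\in[\delta,2\delta]$ for which $\abs\Lambda\leq4\Pi_1^-$. The ratios $r_n=\Pi_n^-/\Pi_n^+$ begin with
\[
  \tfrac12\delta^{3/2}\leq r_1\leq3\delta .
\]

We now perform rounds $n=1,2,\dots$, and claim that at the start of round $n$
\begin{equation}\label{eqnInvariant}
  \abs\Lambda\leq4\Pi_n^-\qquad\text{and}\qquad10^{-3}r_1\leq r_n\leq100\,r_1 .
\end{equation}
Round $n$ changes only $u_n^+$ and $u_n^-$, and has three steps.
\begin{enumerate}
\item Move $u_n^-$ to the integral value nearest the centre of $I_1$ if $r_n\leq r_1$, and of $I_3$ otherwise. This changes $\Lambda$ by at most $\Pi_n^-$. Hence
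\[
  \abs\Lambda\leq5r_n\Pi_n^+\leq10^{-4}\Pi_n^+ .
\]
\item Adjust $u_n^+$ within $I_2$, or within $-I_2$ if $n=1$. Since $r_n$ is bounded below and $K$ is large, we now have
\[
  \abs\Lambda\leq4\Pi_{n+1}^+\leq C\Pi_n^+/K\leq10^{-4}\Pi_n^- .
\]
\item Adjust $u_n^-$ within the window chosen in step (1). This gives $\abs\Lambda\leq4\Pi_{n+1}^-$.
\end{enumerate}

To verify the second part of~\eqref{eqnInvariant}, note that Lemma~\ref{lmaSensitivity} gives
\[
  \frac{r_{n+1}}{r_n}=(1+o(1))\Bigl(\frac{u_n^-}{\abs{u_n^+}}\Bigr)^p\,\frac{\sin\phi_n^+}{\sin\phi_n^-}.
\]
For $n\geq2$, consecutive digits sum to at most $0.4$ in modulus, so both sines exceed $0.91$. The right hand side then lies in $[4,100]$ if we chose $I_1$, and in $[1/100,1/4]$ if we chose $I_3$. For $n=1$ we chose $I_1$, and $\sin\phi_1^+\geq0.1$, so it lies in $[10^{-3},100]$. In each case~\eqref{eqnInvariant} holds for $n+1$.

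Since $\Pi_n^-\leq(C/K)^n$, stopping after sufficiently many rounds gives the required codes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmaTangency}]
Fix a small $\eps$ and a code from Lemma~\ref{lmaSmall}. Vary the amplitude while keeping $\sigma_n$ and $s_n$ fixed. The digits are then inversely proportional to $\eps$, so the sequence remains a code while the relative change in $\eps$ is at most $10^{-3}$. By Lemma~\ref{lmaPass}, the explicit dependence on $\eps$ is given by $\eps\del_\eps a_n=-a_n+o(1)$ and $\eps\del_\eps b_n=-b_n+o(1)$. The contraction gives $\eps\del_\eps\phi_n=O(1)$, and therefore
\begin{equation}\label{eqnSpeed}
  \eps\del_\eps\Lambda=a_0+b_{-1}+o(1)\geq\tfrac12 .
\end{equation}
As $\abs\Lambda$ can be taken arbitrarily small, there are amplitudes arbitrarily close to $\eps$ at which $\Lambda=0$.

We check that this is a generic tangency. Repeat the value of $s_n$ that corresponds to $u_*$ at every index. The system~\eqref{eqnCode} on all of $\Z$ then has a unique solution in $(0,\pi)^\Z$, which must be a constant $\phi_*$. This is a fixed point $P$ of $F$, and is a pass to the right. The linearization of~\eqref{eqnCode} there is a three term recurrence whose middle coefficient is $\sin\phi_*+O(1/K)$, and whose outer coefficients are nonzero and $O(1/K)$. Hence $P$ is hyperbolic.

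Our code agrees with this constant one for large $\abs n$, so $\phi_n\to\phi_*$ as $n\to\pm\infty$ for every $\phi_0\in[-1,1]$. By Lemma~\ref{lmaPass}, the graphs
\[
  \sin\xi=\eps\bigl(Ma_0-\mu_+(\phi_0)\bigr)\qquad\text{and}\qquad
  \sin\xi=-\eps\bigl(Mb_{-1}+\mu_-(\phi_0)\bigr)
\]
over $\phi_0\in[-1,1]$ are thus arcs of the stable and the unstable manifold of $P$, respectively. The difference between their right hand sides is $-\eps M\Sigma(\phi_0)$. When $\Lambda=0$ the arcs are tangent. The tangency is quadratic because $\Sigma''<0$, and it splits with nonzero speed by~\eqref{eqnSpeed}. The only pass to the left is the one with a negative digit.
\end{proof}

\subsection{Free walls at an arbitrary frequency.}\label{sxnFree}

When $m=1$ and $\omega$ is not large we have no large parameter $K$. However, we can still produce one tangency by using passes of very small energy.

\begin{proof}[Proof of Lemma~\ref{lmaLimitMap}]
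Orbits of $F_c$ are described by~\eqref{eqnCode}, with
\[
  a_n=b_n=c\,e^{-(\phi_{n+1}-\phi_n+s_n)/2\omega}\qquad\text{and}\qquad s_n\in2\pi\Z .
\]
Take $s_0=0$, and $s_n=2\pi j$ for $n\neq0$, where $j$ is large. For $n\neq0$ the functions $a_n$ and $b_n$ tend to zero with all their derivatives as $j\to\infty$, locally uniformly in $c$. The contraction argument above therefore applies to the equations with $n\leq-1$, and to those with $n\geq2$. It gives a hyperbolic fixed point, an arc $y=b_{-1}(\phi_0)$ of its unstable manifold, and an arc $y=\cos\phi_1-a_1(\phi_1)$ of its stable manifold.

As $j\to\infty$ these arcs converge to $y=0$ and $y=\cos\phi_1$, with all derivatives in the phase and in $c$. Restrict $\phi_0$ to a compact subinterval of $(-\pi/2,0)$. The map $F_c$ sends the point $(\phi_0,0)$ to
\[
  \bigl(\phi_0-2\omega\ln(\cos\phi_0/c),\ \cos\phi_0\bigr).
\]
The curve $y=\cos\phi_1$ passes through the same height at $\phi_1=-\phi_0$. Hence the horizontal distance between the image of the unstable arc and the stable arc converges to
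\[
  2\phi_0-2\omega\ln\cos\phi_0+2\omega\ln c .
\]
This function has a non-degenerate minimum at $\phi_0=-\arctan(1/\omega)$. Its minimum value vanishes at one $c>0$, and has a positive derivative with respect to $c$. These properties persist for large $j$, and give the required generic tangency.
\end{proof}

\end{document}
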